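\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{recollection}[lemma]{Recollection}
\newtheorem{remarks}[lemma]{Remarks}
\numberwithin{equation}{section}

\newcommand\bG{{\mathbb G}}
\newcommand\bH{{\mathbb H}}
\newcommand\bK{{\mathbb K}}
\newcommand\bL{{\mathbb L}}
\newcommand\bR{{\mathbb R}}
\newcommand\bS{{\mathbb S}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cP{{\mathcal P}}
\newcommand\ol{\overline}
\newcommand\wt{\widetilde}
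\newcommand\wh{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cyl}{Cyl}

\title{Free profinite actions, neighborhood retracts and equivariant compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that the group of $p$-adic integers acts freely on a compact Euclidean neighborhood retract of dimension at most $5$, homotopy equivalent to a circle, with orbit space of dimension at most $7$. The same holds, with other bounds, for every metrizable profinite group of finite cohomological dimension. Such groups therefore act freely on a compact Hilbert cube manifold. Unlike non-trivial compact Lie groups, they also act freely on the universal equivariant compactification of Milnor's universal bundle.

  The construction disproves the type-1 Borsuk--Ulam conjecture of Baum, D\k{a}browski and Hajac (already for ordinary compact spaces), Ageev's conjecture on equivariant maps between Menger compacta, and Edwards' extension of the Hilbert--Smith conjecture to neighborhood retracts.
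\end{abstract}

\noindent MSC 2020: 57S10; 54C55; 55M20; 54H15; 54D35; 54F45; 55S35; 20E18; 57N20

\tableofcontents

\section*{Introduction}

A free action of a compact group $\bG$ need not stay free when the space is compactified. For Lie groups this is well understood. By \cite[Theorem 0.1]{ch}, a principal bundle with compact Lie structure group over a normal base extends across a compactification exactly when it has finite type. Milnor's universal bundle $E\bG$ fails this badly: its \emph{universal equivariant compactification} $\beta_{\bG}E\bG$ contains points fixed by a maximal torus \cite[Proposition 1.7]{ch}. There, as in \cite[Lemma 1.6]{ch}, the fixed points are forced by Borsuk--Ulam phenomena for finite subgroups.

This paper deals with compact groups that have no non-trivial finite subgroups, chiefly the $p$-adic integers $\bZ_p$. Three conjectures predict that their free actions are obstructed nonetheless. All three are tied to the \emph{Hilbert--Smith problem} of ruling out faithful $\bZ_p$-actions on connected manifolds (see \cite{pardon} for background).
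\begin{itemize}[wide]
\item \emph{Baum, D\k{a}browski and Hajac} \cite{bdh}: if a non-trivial compact group $\bG$ acts freely on a non-empty compact Hausdorff space $Z$, there is no equivariant map $Z*\bG\to Z$ out of the join. This is the commutative case of their type-1 noncommutative Borsuk--Ulam conjecture. It holds for groups with torsion, and for locally trivial actions \cite{cdt}.

\item \emph{Ageev} \cite{ageev} (see also \cite{cdt}): if a non-trivial metrizable profinite group acts freely on the Menger compacta $\mu^k$ and $\mu^l$ with $k>l$, there is no equivariant map $\mu^k\to\mu^l$. This was proposed as a way to exclude free $\bZ_p$-actions on manifolds with finite-dimensional orbit space.

\item \emph{Edwards} \cite{edwards}: if an infinite metrizable profinite group acts on a \emph{Euclidean neighborhood retract} (ENR), the points with trivial isotropy form a homology $Z$-set, meaning that their removal changes the homology of no open subset. In particular, no action of this kind on a non-empty ENR could be free.
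\end{itemize}
We show that all three are false.

Throughout, $\bG$ is a metrizable profinite group and $d\ge 2$ is an integer such that
\begin{equation}\label{eq:scd}
  H^j(\bG,M)=0\quad\text{for all $j>d$ and all discrete $\bG$-modules $M$}.
\end{equation}
Such a $d$ exists precisely when $\bG$ has finite cohomological dimension, and $d=2$ works for $\bZ_p$ and for free profinite groups \cite[\S I.3]{serre}. The main result is the following.

\begin{theorem}\label{th:enr}
  The group $\bG$ acts freely on a compact ENR $X$ homotopy equivalent to $\bS^1$, with
  \begin{equation*}
    \dim X\le d+3
    \quad\text{and}\quad
    \dim X/\bG\le 2d+3.
  \end{equation*}
  The action lifts to a free action on the universal cover $\wt X$, which is a contractible ENR.
\end{theorem}

This refutes Edwards' conjecture. It also shows that the Hilbert--Smith statement fails for manifolds modeled on the Hilbert cube $Q$, and that the compactification obstructions of \cite{ch} disappear for these groups.

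\begin{corollary}\label{cor:cpct}
  \begin{enumerate}[(1),wide]
  \item\label{item:q} $\bG$ acts freely on $\bS^1\times Q$.
  \item\label{item:beta} Every numerable principal $\bG$-bundle $\cP$ over a $T_{3\frac12}$ base, of finite type or not, admits an equivariant map to the space $X$ of Theorem \ref{th:enr}. Consequently $\bG$ acts freely on $\beta_{\bG}\cP$, and in particular on $\beta_{\bG}E\bG$.
  \end{enumerate}
\end{corollary}

Call a non-empty compact metrizable space with a free $\bG$-action a \emph{free compactum}. The construction behind Theorem \ref{th:enr} also shows that dimension does not obstruct equivariant maps between free compacta in the way it does for finite groups.

\begin{theorem}\label{th:bu}
  There is a free compactum $F$, with $\dim F\le d+3$ and $\dim F/\bG\le 2d+3$, that receives an equivariant map from every free compactum with finite-dimensional orbit space. In particular:
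  \begin{enumerate}[(1),wide]
  \item\label{item:bdh} there is an equivariant map $F*\bG\to F$;
  \item\label{item:ageev} for free actions on Menger compacta with $\dim\mu^k/\bG=k$, there are equivariant maps $\mu^k\to\mu^{2d+3}$ for all $k$.
  \end{enumerate}
\end{theorem}

Among $p$-adic Lie groups, torsion is thus the only obstruction.

\begin{corollary}\label{cor:padic}
  For a compact $p$-adic Lie group $\bH$ the following are equivalent.
  \begin{enumerate}[(a),wide]
  \item\label{item:tf} $\bH$ is torsion-free.
  \item\label{item:cenr} $\bH$ acts freely on a contractible ENR.
  \item\label{item:ccpct} $\bH$ acts freely on a contractible compact metrizable space.
  \item\label{item:be} $\bH$ acts freely on $\beta_{\bH}E\bH$.
  \item\label{item:join} Some non-empty compact Hausdorff free $\bH$-space $Z$ admits an equivariant map $Z*\bH\to Z$.
  \end{enumerate}
\end{corollary}

The closest earlier results known to us are two. Dranishnikov \cite{dran} constructed free profinite actions on $\mu^k$. That space is $k$-dimensional and locally $(k-1)$-connected, so it falls one degree short of being an ENR. Bestvina and Edwards constructed a free $\bZ_p$-action on a two-dimensional cell-like compactum (see \cite{edwards,zyang}), which is contractible in the sense of shape theory.

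The proof has two stages. Sections \ref{se:mod} and \ref{se:lim} build a finite-dimensional free compactum whose identity is approximated by equivariant maps that factor through polyhedra up to small homotopies. We do this by replacing the high-dimensional simplices of a complex with coinduced spaces. Modifying a complex one simplex at a time is the method of Edwards--Walsh resolutions \cite{walsh}, and of the dimension-raising actions of Raymond--Williams \cite{rw}, Dranishnikov--West \cite{dw} and Levin \cite{levin}. What we add is the vanishing result of Proposition \ref{pr:acyc} and the lifting property it implies. Section \ref{se:tel} then glues in these self-maps over a dense set of points of the circle. That step adapts the mapping telescope of Conner--Floyd \cite{cf} and the mapping torus of Mather \cite{mather} so that they operate at all scales at once.

\section{Coinduced modifications and controlled lifting}\label{se:mod}

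Dimension means covering dimension, for whose standard properties we refer to \cite{eng}. Homology has integer coefficients. Fix integers
\begin{equation*}
  n\ge d+2
  \quad\text{and}\quad
  m:=n+d,
  \qquad\text{so that}\qquad
  n+2\le m\le 2n-2.
\end{equation*}
A \emph{$\bG$-complex} is a finite simplicial complex with a simplicial $\bG$-action that is trivial on some open subgroup. Simplices are closed, and $Y^{(j)}$ denotes the $j$-skeleton of $Y$.

\begin{recollection}\label{rec:coh}
  Let $\bH\le\bG$ be open. We use the following facts from \cite[\S\S I.2, I.3]{serre}.
  \begin{enumerate}[(I),wide]
  \item\label{item:sub} Condition \eqref{eq:scd} holds for $\bH$ too.
  \item\label{item:cont} If $M_{\bL}$ is a direct system of $\bH/\bL$-modules, with $\bL$ ranging over a basis of open normal subgroups, then $\varinjlim H^j(\bH/\bL,M_{\bL})\cong H^j(\bH,\varinjlim M_{\bL})$.
  \item\label{item:coind} A module is \emph{coinduced} if it is isomorphic to the module $C(\bH,B)$ of locally constant functions to some abelian group $B$. Such modules have no cohomology in positive degrees. They are preserved by finite direct sums, by induction from open subgroups, and by tensoring with \emph{lattices} (discrete modules that are free of finite rank over $\bZ$).
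  \end{enumerate}
\end{recollection}

The spaces we work with resemble wedges of $n$-spheres below dimension $2n$.

\begin{definition}
  A finite complex $T$ is \emph{spherical} if it is $(n-1)$-connected, $H_n(T)$ is free, and $H_i(T)=0$ for $n<i<2n$.
\end{definition}

Finite products of spherical complexes are spherical by the K\"unneth formula, and $H_n$ takes these products to direct sums.

\begin{lemma}\label{le:pi}
  For spherical $T$ and $i\le 2n-2$, composition gives a natural isomorphism $H_n(T)\otimes\pi_i(\bS^n)\cong\pi_i(T)$.
\end{lemma}
\begin{proof}
  In this range $\pi_i(\bS^n)$ consists of suspensions, so composition is bilinear. A basis of $\pi_n(T)=H_n(T)$ gives a $(2n-1)$-connected map $\bigvee\bS^n\to T$. The inclusion $\bigvee\bS^n\to\prod\bS^n$ is also $(2n-1)$-connected, and the claim follows.
\end{proof}

\begin{construction}\label{con:r}
  Let $Y$ be a $\bG$-complex and $\bL\trianglelefteq\bG$ an open normal subgroup acting trivially on it. We define a $\bG/\bL$-space $R_{\bL}(Y)$, with subspaces
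  \begin{equation*}
    R_{\bL}(K)=\bigcup_{\Delta\subseteq K}R_{\bL}(\Delta)
    \quad\text{for subcomplexes }K\subseteq Y,
    \qquad
    gR_{\bL}(K)=R_{\bL}(gK),
  \end{equation*}
  by induction on the dimension of the simplices $\Delta$.

  For $\dim\Delta\le n$ put $R_{\bL}(\Delta):=\Delta$. For each $\Delta$ of dimension $j>n$ put
  \begin{equation}\label{eq:r}
    R_{\bL}(\Delta):=\prod_{g\in\bG/\bL}R_{\bL}(g\,\partial\Delta),
  \end{equation}
  and glue this space to $R_{\bL}(Y^{(j-1)})$ along the embedding
  \begin{equation}\label{eq:emb}
    R_{\bL}(\partial\Delta)\ni a\longmapsto (ga)_g\in R_{\bL}(\Delta).
  \end{equation}
  An element $h\in\bG$ maps $R_{\bL}(\Delta)$ to $R_{\bL}(h\Delta)$ by $(hu)_g:=u_{gh}$. This action is compatible with \eqref{eq:emb}. By construction $R_{\bL}(K)\cap R_{\bL}(K')=R_{\bL}(K\cap K')$.

  Give $Y^{(n)}$ its barycentric subdivision, with vertices ordered by dimension, and form the products \eqref{eq:r} as products of ordered simplicial complexes. Then \eqref{eq:emb} is the inclusion of a full subcomplex. Hence $R_{\bL}(Y)$ is a $\bG$-complex and the $R_{\bL}(K)$ are subcomplexes.

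  We need three further maps. Each is the identity on $Y^{(n)}$ and is defined recursively on $u\in R_{\bL}(\Delta)$, compatibly with \eqref{eq:emb}.
  \begin{itemize}[wide]
  \item An equivariant map $\rho:R_{\bL}(Y)\to Y$, defined by a convex combination in $\Delta$:
    \begin{equation*}
      \rho(u):=\frac1{|\bG/\bL|}\sum_{g\in\bG/\bL}g^{-1}\rho(u_g).
    \end{equation*}
  \item A retraction $\kappa:R_{\bL}(Y)\to Y^{(n)}$, generally not equivariant, defined by $\kappa(u):=\kappa(u_1)$. Both $\rho$ and $\kappa$ send $R_{\bL}(\Delta)$ into $\Delta$.
  \item For $\bL'\le\bL$, an equivariant map $R_{\bL}(Y)\to R_{\bL'}(Y)$, whose $g\bL'$-coordinate at $u$ is the image of $u_{g\bL}$. These maps form a direct system, commute with $\rho$, and send $R_{\bL}(K)$ into $R_{\bL'}(K)$.
  \end{itemize}
\end{construction}

\begin{lemma}\label{le:sph}
  \begin{enumerate}[(1),wide]
  \item\label{item:simp} Every $R_{\bL}(\Delta)$ is spherical. For $i<2n$ the group $H_i(R_{\bL}(\Delta),R_{\bL}(\partial\Delta))$ is free, and it vanishes unless $i=\min(n,\dim\Delta)$.
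  \item\label{item:subc} If $K\subseteq Y$ is $(n-1)$-connected, then $R_{\bL}(K)$ is spherical and $\rho_*:H_n(R_{\bL}(K))\to H_n(K)$ is onto.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We prove both by induction on dimension. They are clear in dimensions $\le n$.

  If $\dim\Delta>n$, then $\partial\Delta$ is $(n-1)$-connected, so $R_{\bL}(\partial\Delta)$ is spherical by \ref{item:subc}. The product \eqref{eq:r} is then spherical as well. Projection onto the factor $g=1$ is a left inverse to \eqref{eq:emb}, so the relative homology is a direct summand of the reduced homology of $R_{\bL}(\Delta)$. This gives \ref{item:simp}.

  For \ref{item:subc}, start with the spherical complex $K^{(n)}$ and attach the $R_{\bL}(\Delta)$, $\dim\Delta>n$, in order of dimension. Each attachment preserves simple connectivity by van Kampen's theorem. It preserves the homological conditions by \ref{item:simp} and the long exact sequence. Finally, $\rho_*$ is onto because $H_n(K^{(n)})\to H_n(K)$ is.
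\end{proof}

Write
\begin{equation*}
  A_{\bL}(K):=\ker\bigl(H_n(R_{\bL}(K))\xrightarrow{\ \rho_*\ }H_n(K)\bigr),
  \qquad
  A(K):=\varinjlim_{\bL}A_{\bL}(K).
\end{equation*}
The next result is the only place where \eqref{eq:scd} is used.

\begin{proposition}\label{pr:acyc}
  Let $K\subseteq Y$ be an $(n-1)$-connected subcomplex with $H_i(K)=0$ for $n<i<m$, invariant under an open subgroup $\bH\le\bG$. Then
  \begin{equation*}
    H^j(\bH,A(K)\otimes M)=0
  \end{equation*}
  for all $j\ge1$ and every discrete $\bH$-module $M$ that is finitely generated over $\bZ$.
\end{proposition}
\begin{proof}
  Because $R_{\bL}$ preserves intersections, $R_{\bL}(K)$ is the homotopy colimit of the subcomplexes $R_{\bL}(\Delta)$ over the face poset of $K$. Take the homology spectral sequence of this homotopy colimit \cite[\S XII.5]{bk} and pass to the direct limit over $\bL$. The result is a spectral sequence of discrete $\bH$-modules
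  \begin{equation*}
    E^1_{a,b}=\bigoplus_{\Delta_0\subsetneq\cdots\subsetneq\Delta_a\subseteq K}\varinjlim_{\bL}H_b(R_{\bL}(\Delta_0))
    \quad\Longrightarrow\quad
    \varinjlim_{\bL}H_{a+b}(R_{\bL}(K)).
  \end{equation*}
  By Lemma \ref{le:sph}, the only non-zero rows with $b<2n$ are $b=0$ and $b=n$. The row $b=0$ computes $H_*(K)$, and the edge map is $\rho_*$. Writing $C_a:=E^1_{a,n}$, we obtain exact sequences
  \begin{equation*}
    H_{n+a+1}(K)\longrightarrow H_a(C_\bullet)\longrightarrow\varinjlim_{\bL}H_{n+a}(R_{\bL}(K))\xrightarrow{\ \rho_*\ }H_{n+a}(K),
    \qquad 0\le a<n.
  \end{equation*}
  The first term vanishes for $0\le a\le d-2$ by hypothesis. The third vanishes for $a\ge1$, since $R_{\bL}(K)$ is spherical. So $H_0(C_\bullet)\cong A(K)$ and $H_a(C_\bullet)=0$ for $1\le a\le d-2$. With $D:=\ker(C_{d-1}\to C_{d-2})$, the sequence
  \begin{equation}\label{eq:res}
    0\to D\to C_{d-1}\to\cdots\to C_0\to A(K)\to0
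  \end{equation}
  is therefore exact.

  Each $C_a$ is coinduced. To see this, let $\bK\le\bH$ be the stabilizer of a chain $\Delta_0\subsetneq\cdots\subsetneq\Delta_a$. The corresponding summand vanishes if $\dim\Delta_0\le n$. Otherwise it is the direct limit of
  \begin{equation*}
    H_n(R_{\bL}(\Delta_0))=\prod_{g\in\bG/\bL}H_n(R_{\bL}(g\,\partial\Delta_0)),
  \end{equation*}
  on which $\bK$ acts by right translation of the index $g$. The factor indexed by $g$ depends only on the coset $g\bK$, so the limit is a finite sum of modules of the form $C(\bK,B)$. Summing over the $\bH$-orbit of the chain amounts to inducing from $\bK$ to $\bH$, and Recollection \ref{rec:coh}\ref{item:coind} applies.

  If $M$ is a lattice, then \eqref{eq:res} stays exact after tensoring with $M$, and its $d$ middle terms stay coinduced. Dimension shifting gives
  \begin{equation*}
    H^j(\bH,A(K)\otimes M)\cong H^{j+d}(\bH,D\otimes M)=0,\qquad j\ge1.
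  \end{equation*}
  A general $M$ is a module over a finite quotient of $\bH$, so it has a resolution $0\to M_1\to M_0\to M\to0$ by lattices. The group $A(K)$ is torsion-free, so tensoring with it preserves exactness. The long exact cohomology sequence finishes the proof.
\end{proof}

We now turn this vanishing into a lifting property. Fix a $\bG$-complex $Y$ and one of its modifications $P:=R_{\bK}(Y)$. For simplices $\sigma\subseteq Y$ put
\begin{equation*}
  P_\sigma:=R_{\bK}(\sigma),\qquad \partial P_\sigma:=R_{\bK}(\partial\sigma).
\end{equation*}
Let $S$ be an $m$-connected $\bG$-complex, and triangulate $P\times S$ by barycentrically subdividing the product cells. Let $Y'$ be any iterated barycentric subdivision of the $m$-skeleton of $P\times S$. For open normal $\bL\le\bK$ acting trivially on $S$, denote by $q$ the composite
\begin{equation*}
  R_{\bL}(Y')\xrightarrow{\ \rho\ }Y'\longrightarrow P.
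\end{equation*}

\begin{proposition}\label{pr:lift}
  There is an $\bL$ with the following property. For every free compactum $Z$ with $\dim Z/\bG\le2n-2$ and every equivariant $\phi:Z\to P$, there is an equivariant $\phi':Z\to R_{\bL}(Y')$ such that
  \begin{equation*}
    \phi(z)\in P_\sigma\ \Longrightarrow\ q\phi'(z)\in P_\sigma
  \end{equation*}
  for all $z\in Z$ and all simplices $\sigma\subseteq Y$.
\end{proposition}
\begin{proof}
  \textbf{(I) The fibrations.} Put $K_\sigma:=Y'\cap(P_\sigma\times S)$. The projection $K_\sigma\to P_\sigma$ is $m$-connected and $P_\sigma$ is spherical. Hence $H_n(K_\sigma)\cong H_n(P_\sigma)$, and $K_\sigma$ satisfies the hypotheses of Proposition \ref{pr:acyc} for the stabilizer $\bG_\sigma$ of $\sigma$.

  By Lemma \ref{le:sph}, $q:R_{\bL}(K_\sigma)\to P_\sigma$ is a map of spherical complexes. On $H_n$ it is a surjection of free abelian groups with kernel $A_{\bL}(K_\sigma)$. Replace it by the fibration
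  \begin{equation*}
    \Pi_{\bL}(\sigma):=\left\{(u,\gamma)\in R_{\bL}(K_\sigma)\times P_\sigma^{[0,1]}\ :\ \gamma(0)=q(u)\right\}\longrightarrow P_\sigma,
    \qquad (u,\gamma)\mapsto\gamma(1).
  \end{equation*}
  Lemma \ref{le:pi} shows that $q$ is onto on $\pi_i$ for $i\le2n-2$. It follows that the fiber is $(n-1)$-connected and that
  \begin{equation}\label{eq:fib}
    \pi_{i-1}(\text{fiber})\cong A_{\bL}(K_\sigma)\otimes\pi_{i-1}(\bS^n),\qquad n<i\le2n-2.
  \end{equation}
  These identifications are $\bG_\sigma$-equivariant and natural in $\bL$. The spaces $\Pi_{\bL}(\sigma)$ increase with $\sigma$ and are permuted by $\bG$.

  \medskip\noindent\textbf{(II) A universal lift.} Give the infinite join $E(\bG/\bL)$ its CW structure, and let $W_{\bL}$ be the $(2n-2)$-skeleton of the free $\bG/\bL$-CW complex $P\times E(\bG/\bL)$. We claim that for some $\bL$ there is an equivariant map
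  \begin{equation*}
    w:W_{\bL}\longrightarrow\bigcup_\sigma\Pi_{\bL}(\sigma)
  \end{equation*}
  over $P$ that sends the part lying over each $P_\sigma$ into $\Pi_{\bL}(\sigma)$.

  For $\bL'\le\bL$ we have a cellular map $W_{\bL'}\to W_{\bL}$ and maps $\Pi_{\bL}(\sigma)\to\Pi_{\bL'}(\sigma)$. A partially constructed $w$ for $\bL$ thus induces one for $\bL'$, and we are free to shrink $\bL$ finitely many times.

  Treat the finitely many orbits of simplices $\sigma$ in order of dimension. The sets $P_\sigma\setminus\partial P_\sigma$ are pairwise disjoint. It therefore suffices, for one $\sigma$ in each orbit, to extend $w$ from the part over $\partial P_\sigma$ to the part over $P_\sigma$, equivariantly for $\Gamma:=\bG_\sigma/\bL$. This means extending a partial section of the fibration
  \begin{equation*}
    \Pi_{\bL}(\sigma)\times_\Gamma E(\bG/\bL)\longrightarrow P_\sigma\times_\Gamma E(\bG/\bL)
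  \end{equation*}
  over the $(2n-2)$-skeleton of its base. We apply obstruction theory \cite[Chapter VI]{wh}.

  The section extends over the $n$-skeleton because the fiber is $(n-1)$-connected. Suppose it is defined over the $(i-1)$-skeleton, with $n<i\le2n-2$. The obstruction cocycle vanishes on the $i$-cells over $\partial P_\sigma$, so it defines a class in the Borel cohomology group
  \begin{equation}\label{eq:obs}
    H^i_\Gamma\bigl(P_\sigma,\partial P_\sigma;\ A_{\bL}(K_\sigma)\otimes\pi_{i-1}(\bS^n)\bigr).
  \end{equation}
  By Lemma \ref{le:sph}\ref{item:simp}, the homology of $(P_\sigma,\partial P_\sigma)$ below degree $2n$ is a lattice $\Lambda$ concentrated in a single degree $b\le n$. The Serre spectral sequence then identifies \eqref{eq:obs} with
  \begin{equation*}
    H^{i-b}\bigl(\bG_\sigma/\bL,\ A_{\bL}(K_\sigma)\otimes M\bigr),
    \qquad M:=\Hom(\Lambda,\pi_{i-1}(\bS^n)).
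  \end{equation*}
  Here $i-b\ge1$, and $M$ is finitely generated and independent of $\bL$. By Recollection \ref{rec:coh}\ref{item:cont} and Proposition \ref{pr:acyc}, these groups have direct limit zero.

  Obstruction classes are natural, so ours vanishes after $\bL$ is shrunk. The section then extends over the $i$-skeleton, after a change on the $(i-1)$-cells not lying over $\partial P_\sigma$. Finitely many such steps prove the claim. We fix the resulting $\bL$.

  \medskip\noindent\textbf{(III) Arbitrary domains.} Let $Z$ and $\phi$ be as in the statement. The finite group $\bG/\bL$ acts freely on the compact space $Z/\bL$, so there is an equivariant map $Z/\bL\to E(\bG/\bL)$. Together with $\phi$ it gives an equivariant map from $Z/\bL$ to a finite invariant subcomplex of $P\times E(\bG/\bL)$.

  Let $e$ be a top-dimensional open cell of that subcomplex, and suppose $\dim e>2n-2$. Its translates are disjoint. The preimage of a closed ball in $e$ therefore embeds in $Z/\bG$, and so has dimension less than $\dim e$. We can change the map on this preimage, relative to the preimage of the boundary sphere, so that it takes values in that sphere. We then push radially onto the boundary of $e$, and do the same equivariantly on the translates of $e$.

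  Repeating this yields an equivariant map $Z\to W_{\bL}$, and no point has left a subcomplex in which it started. Compose with $w$ and with $(u,\gamma)\mapsto u$ to obtain $\phi'$.
\end{proof}

\section{Inverse limits and Borsuk--Ulam conjectures}\label{se:lim}

Iterating Proposition \ref{pr:lift} makes the action free in the limit while keeping the dimension bounded.

\begin{theorem}\label{th:f}
  For every $n\ge d+2$ there is a free compactum $F=F_n$ with the following properties.
  \begin{enumerate}[(1),wide]
  \item\label{item:dim} $\dim F\le n$ and $\dim F/\bG\le n+d$.
  \item\label{item:univ} Every free compactum $Z$ with $\dim Z/\bG\le2n-2$ admits an equivariant map to $F$.
  \item\label{item:null} There is an equivariant map $F*\bG\to F$. In particular, $F$ has an equivariant self-map that is null-homotopic.
  \item\label{item:small} Fix a metric on $F$. For every $\varepsilon>0$ there is a homotopy $h_s:F\to F$, $s\in[0,1]$, such that $h_0$ is equivariant, $h_1$ factors through a compact polyhedron, and $\dist(h_s(y),y)\le\varepsilon$ for all $s$ and $y$.
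  \end{enumerate}
\end{theorem}
\begin{proof}
  Choose open normal subgroups $\bG_1\ge\bG_2\ge\cdots$ with trivial intersection. The join $S_k:=(\bG/\bG_k)^{*(m+2)}$ is an $m$-connected $\bG$-complex, all of whose isotropy groups equal $\bG_k$. We build a sequence of non-empty $\bG$-complexes and equivariant maps
  \begin{equation*}
    Y_0\longleftarrow P_0\longleftarrow Y_1\xleftarrow{\ \rho\ }P_1\longleftarrow Y_2\xleftarrow{\ \rho\ }P_2\longleftarrow\cdots,
  \end{equation*}
  starting with a point $Y_0=P_0$. Given $P_{k-1}$, let $Y_k$ be the $m$-skeleton of $P_{k-1}\times S_k$. Fix a metric on $Y_k$ and subdivide it until
  \begin{equation}\label{eq:mesh}
    \text{every simplex of $Y_k$ has image of diameter $\le2^{-k}$ in each $Y_j$, $j\le k$}.
  \end{equation}
  Then put $P_k:=R_{\bL}(Y_k)$, with $\bL$ supplied by Proposition \ref{pr:lift}. Define
  \begin{equation*}
    F:=\varprojlim Y_k=\varprojlim P_k.
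  \end{equation*}
  The isotropy groups of $Y_k$ lie in $\bG_k$, so $F$ is a free compactum.

  \medskip\noindent\textbf{\ref{item:dim}:} The space $F/\bG=\varprojlim Y_k/\bG$ has dimension at most $m$. For the other bound, consider $F\to P_k\xrightarrow{\kappa}Y_k^{(n)}$. If two points have the same image under this map, their $Y_k$-coordinates lie in simplices that meet. By \eqref{eq:mesh}, the diameters of the fibers tend uniformly to $0$ as $k\to\infty$. Hence $\dim F\le n$.

  \medskip\noindent\textbf{\ref{item:univ}:} We prove a more precise statement, of which \ref{item:univ} is the case $k=0$.
  \begin{quote}
    $(\dagger)$ Let $Z$ be a free compactum with $\dim Z/\bG\le2n-2$, and let $\phi_k:Z\to P_k$ be equivariant. There is an equivariant $\psi:Z\to F$ whose $Y_j$-coordinate is within $2^{1-k}$ of that of $\phi_k$, for each $j\le k$.
  \end{quote}
  Proposition \ref{pr:lift} gives equivariant maps $\phi_l:Z\to P_l$ for all $l>k$, such that the images of $\phi_l(z)$ and $\phi_{l+1}(z)$ in $Y_l$ lie in a common simplex for $l\ge k$. By \eqref{eq:mesh}, their images in $Y_j$ are at most $2^{-l}$ apart for $j\le l$. So for each $j$ the $Y_j$-coordinates of the $\phi_l$ converge uniformly. The limits are equivariant and compatible with the bonding maps, and they define $\psi$.

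  \medskip\noindent\textbf{\ref{item:null}:} Let $\pi:F\to K$ be a map to a compact polyhedron of dimension at most $m$, with mapping cylinder $\Cyl(\pi)\supset F$. Attach $\bG\times\Cyl(\pi)$ to $F$ along the action map $\bG\times F\to F$:
  \begin{equation*}
    Z_\pi:=F\cup_{\bG\times F}\bigl(\bG\times\Cyl(\pi)\bigr).
  \end{equation*}
  With $\bG$ translating the first factor, this is a free compactum. Its orbit space is the union of $F/\bG$, $F\times(0,1)$ and $K$. The countable sum theorem and \ref{item:dim} give
  \begin{equation*}
    \dim Z_\pi/\bG\le\max(m,n+1)=m\le2n-2.
  \end{equation*}
  When $K$ is a point, $Z_\pi$ is the join $F*\bG$ with its diagonal action, via $(g,y,s)\mapsto(1-s)\,gy+s\,g$. So \ref{item:univ} provides an equivariant map $F*\bG\to F$. Its restriction to $F$ extends over a cone, and is therefore null-homotopic.

  \medskip\noindent\textbf{\ref{item:small}:} Now let $\pi$ be the projection $F\to Y_{k+1}$. Since $\pi$ is equivariant, the collapse $\Cyl(\pi)\to Y_{k+1}$ extends to an equivariant map $Z_\pi\to Y_{k+1}$. Compose this with $Y_{k+1}\to P_k$ and apply $(\dagger)$, obtaining $\psi:Z_\pi\to F$. Put
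  \begin{equation*}
    h_s(y):=\psi(1,y,s),
  \end{equation*}
  where $s$ is the cylinder coordinate. Then $h_0=\psi|_F$ is equivariant and $h_1$ factors through $Y_{k+1}$. For $j\le k$, the $Y_j$-coordinates of $h_s(y)$ and $y$ are within $2^{1-k}$ of each other. Taking $k$ large gives the required estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bu}]
  Take $F:=F_{d+3}$. The dimension bounds and \ref{item:bdh} are part of Theorem \ref{th:f}. A free compactum with finite-dimensional orbit space maps equivariantly to $F_n$ for large $n$. For $n\ge d+4$ we have
  \begin{equation*}
    \dim F_n/\bG\le n+d\le2(n-1)-2,
  \end{equation*}
  so $F_n$ maps equivariantly to $F_{n-1}$. Composing these maps proves the main assertion.

  For \ref{item:ageev} we use two known facts. Free actions on $\mu^k$ with $k$-dimensional orbit space exist \cite{dran}. For such an action on $\mu^l$, every free compactum with orbit space of dimension at most $l$ maps equivariantly to $\mu^l$ \cite{ageev}. We thus obtain equivariant maps $\mu^k\to F\to\mu^{2d+3}$.
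\end{proof}

\section{Dense telescopes and equivariant compactifications}\label{se:tel}

In a mapping telescope, sliding forward applies the gluing maps. We arrange for the maps of Theorem \ref{th:f}\ref{item:small} to be met after arbitrarily short times, which makes small sets contractible in slightly larger ones.

\begin{proposition}\label{pr:tel}
  Let $F$ be a finite-dimensional free compactum with properties \ref{item:null} and \ref{item:small} of Theorem \ref{th:f}. There is a free compactum $X$ with an invariant map $X\to\bR/\bZ$ such that
  \begin{itemize}[wide]
  \item every fiber is equivariantly homeomorphic to $F$;
  \item $X$ is an ENR;
  \item the infinite cyclic cover $\wt X$ pulled back from $\bR\to\bR/\bZ$ is contractible.
  \end{itemize}
\end{proposition}
\begin{proof}
  Choose distinct cosets $T_1,T_2,\ldots$ of $\bZ$ in $\bR$ whose union $T$ is dense. Let $\wh\bR$ be the ordered set obtained from $\bR$ by inserting an immediate predecessor $t^-$ of each $t\in T$. In the order topology it is locally compact and metrizable. The map $\wh\bR\to\bR$, $a\mapsto\ol a$, that identifies $t^-$ with $t$ is continuous and proper.

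  \medskip\noindent\textbf{(I) The gluing maps.} Let $r_1:F\to F$ be equivariant and null-homotopic. For $k\ge2$ we will choose $\varepsilon_k\le2^{-k}$ and a homotopy $h^k$ as in Theorem \ref{th:f}\ref{item:small} for $\varepsilon_k$, and put $r_k:=h^k_0$. For $t\in T_k$ write $r^t:=r_k$.

  For $a\le b$ in $\wh\bR$, let $\Phi^k_{b,a}:F\to F$ be the composite of the maps
  \begin{equation*}
    r^t,\qquad t\in T_1\cup\cdots\cup T_k,\quad a<t\le b,
  \end{equation*}
  applied in increasing order of $t$. Each condition $a<t\le b$ is open and closed, so $\Phi^k_{b,a}$ is locally constant in $(a,b)$.

  In the range $\ol b-\ol a\le1$, only finitely many words $\Phi^{k-1}_{b,a}$ occur, and $\Phi^k_{b,a}$ arises from such a word by inserting $r_k$ at most twice. By uniform continuity we can choose $\varepsilon_k$ so small that $\Phi^k_{b,a}$ is uniformly within $2^{-k}$ of $\Phi^{k-1}_{b,a}$ throughout this range. The limit $\Phi_{b,a}:=\lim_k\Phi^k_{b,a}$ then exists in that range, and by composition for all $a\le b$. It is jointly continuous in $a$, $b$ and the point of $F$, and it satisfies
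  \begin{equation}\label{eq:cocy}
    \Phi_{a,a}=\mathrm{id},\qquad
    \Phi_{t,t^-}=r^t,\qquad
    \Phi_{c,b}\circ\Phi_{b,a}=\Phi_{c,a}.
  \end{equation}

  \medskip\noindent\textbf{(II) The space.} Define
  \begin{equation*}
    \wt X:=\bigl(\wh\bR\times F\bigr)\big/\bigl((t^-,y)\sim(t,r^ty),\ t\in T\bigr),
    \qquad
    X:=\wt X/\bZ.
  \end{equation*}
  Write $[a,y]$ for the class of $(a,y)$. Each class has a unique representative with $a\in\bR$.

  The equivalence relation is closed. Indeed, take convergent sequences with $(a_\nu,y_\nu)\sim(a'_\nu,y'_\nu)$. After passing to a subsequence, the numbers $\ol{a_\nu}=\ol{a'_\nu}$ are constant or strictly monotone. In the first case the limits are equivalent, by continuity of the gluing map involved. In the second case $a_\nu$ and $a'_\nu$ have the same limit in $\wh\bR$. Moreover each $T_k$ is met only finitely often and $\varepsilon_k\to0$, so $\dist(y_\nu,y'_\nu)\to0$ and the two limits coincide.

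  It follows that $X$ is compact metrizable and that $\wh\bR\times F\to\wt X$ is proper. The gluing maps are equivariant, so $\bG$ acts continuously on $\wt X$ and on $X$. The map $[a,y]\mapsto\ol a$ is invariant, and its fibers are equivariantly homeomorphic to $F$. In particular both actions are free. Hurewicz's theorem on dimension-lowering maps gives
  \begin{equation}\label{eq:hur}
    \dim X\le\dim F+1,\qquad \dim X/\bG\le\dim F/\bG+1.
  \end{equation}

  \medskip\noindent\textbf{(III) Sliding forward.} For $t\in\bR$ and $s\ge0$ put
  \begin{equation*}
    \varphi_s[t,y]:=[t+s,\Phi_{t+s,t}(y)].
  \end{equation*}
  This is continuous on $\wt X\times[0,\infty)$. Indeed, the map
  \begin{equation*}
    \{(a,b,y)\ :\ a\le b\}\longrightarrow\wt X\times[0,\infty),
    \qquad (a,b,y)\mapsto\bigl([a,y],\ol b-\ol a\bigr),
  \end{equation*}
  is a proper continuous surjection, hence a quotient map. By \eqref{eq:cocy}, its composite with $\varphi$ is the continuous map $(a,b,y)\mapsto[b,\Phi_{b,a}(y)]$.

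  For $\tau\in T$, let $\wt X_{<\tau}$ be the open set lying over $(-\infty,\tau)$. The formula $\lambda_\tau[a,y]:=\Phi_{\tau^-,a}(y)$ defines a continuous map $\wt X_{<\tau}\to F$. Sliding each point forward to level $\tau$ is a homotopy from the inclusion $\wt X_{<\tau}\to\wt X$ to the map
  \begin{equation}\label{eq:slide}
    x\longmapsto[\tau,r^\tau\lambda_\tau(x)].
  \end{equation}

  \medskip\noindent\textbf{(IV) Local contractibility.} Let $U$ be an open neighborhood of $x_0=[t,y]$, with $t\in\bR$. Choose $\delta>0$ such that $[b,z]\in U$ whenever $t\le b\le t+\delta$ and $\dist(z,y)<2\delta$. The set $T$ remains dense when finitely many cosets are removed. We can therefore find $\tau\in T_k\cap(t,t+\delta)$, with $k\ge2$ and $\varepsilon_k<\delta$, so close to $t$ that
  \begin{equation*}
    \dist(\Phi_{b,t}(y),y)<\delta\qquad\text{for }t\le b\le\tau.
  \end{equation*}
  Follow the sliding homotopy of (III) by $x\mapsto[\tau,h^k_s\lambda_\tau(x)]$, $s\in[0,1]$. This deforms the inclusion of $\wt X_{<\tau}$ to a composite
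  \begin{equation*}
    \wt X_{<\tau}\xrightarrow{\ \alpha\ }K\xrightarrow{\ \omega\ }\wt X
  \end{equation*}
  with $K$ a compact polyhedron. By our choices the whole track of $x_0$ lies in $U$, and hence so do the tracks of all points in some neighborhood $V$ of $x_0$. Shrink $V$ until $\alpha(V)$ lies in a contractible neighborhood of $\alpha(x_0)$ contained in $\omega^{-1}(U)$. The inclusion $V\to U$ is then null-homotopic.

  Thus $X$ and $\wt X$ are locally contractible. They are also locally compact, separable metrizable and finite-dimensional, so they are ENRs by Borsuk's theorem \cite[\S IV.8]{doldbook}.

  \medskip\noindent\textbf{(V) Contractibility.} A compact subset of $\wt X$ lies in $\wt X_{<\tau}$ for some $\tau\in T_1$. For this $\tau$ the map \eqref{eq:slide} is null-homotopic, because $r_1$ is. So $\wt X$ is weakly contractible, and being an ENR it is contractible.
\end{proof}

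\begin{proof}[Proof of Theorem \ref{th:enr}]
  Apply Proposition \ref{pr:tel} to $F_{d+2}$. The dimension bounds follow from \eqref{eq:hur} and Theorem \ref{th:f}\ref{item:dim}. The ENR $X$ has a contractible infinite cyclic cover, so it is homotopy equivalent to $\bS^1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cpct}]
  \textbf{\ref{item:q}:} We use two theorems from \cite{chapman}. The product of a compact absolute neighborhood retract with $Q$ is a $Q$-manifold, and homotopy equivalent compact connected $Q$-manifolds whose fundamental group has trivial Whitehead group are homeomorphic. Since $\mathrm{Wh}(\bZ)=0$, we get $X\times Q\cong\bS^1\times Q$. Let $\bG$ act on the factor $X$.

  \medskip\noindent\textbf{\ref{item:beta}:} The associated bundle $\cP\times_{\bG}\wt X$ is numerable with contractible fiber, so it has a section \cite{doldpart}. A section is the same thing as an equivariant map $\cP\to\wt X$. Its composite with $\wt X\to X$ has compact target, and so extends equivariantly to $\beta_{\bG}\cP$. A $\bG$-space that maps equivariantly to a free one is free.
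\end{proof}

The contractible space $\wt X$ is not compact. If finite dimensionality is not required, a compact one is easily obtained.

\begin{lemma}\label{le:contr}
  There is a contractible free compactum.
\end{lemma}
\begin{proof}
  By Theorem \ref{th:f}\ref{item:null} there is a homotopy $f_s:F\to F$ with $f_0$ equivariant and $f_1$ constant at some $y_*$. Let $B$ be the cone $\bG\times[0,1]/\bG\times\{0\}$, and put $b_*:=(1,1)\in B$. The map
  \begin{equation*}
    \Psi:B\times F\to F,\qquad \Psi((g,s),y):=gf_s(g^{-1}y),
  \end{equation*}
  is well defined and equivariant, and $\Psi(b_*,y)=y_*$ for all $y$. Consider the free compactum
  \begin{equation*}
    Z:=\Bigl\{(b_k,y_k)_{k\ge1}\in\prod_{k\ge1}(B\times F)\ :\ y_k=\Psi(b_k,y_{k+1})\text{ for all }k\Bigr\}.
  \end{equation*}
  Fix a contraction of $B$ to $b_*$. During the time interval $[k-1,k]$, apply it to $b_k$ and recompute $y_k,\ldots,y_1$ from the defining equations, leaving the other coordinates unchanged. From time $k$ onward the first $k$ coordinates all equal $(b_*,y_*)$. The deformation therefore extends continuously to time $\infty$, where it is constant.
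\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:padic}]
  \textbf{\ref{item:tf} $\Rightarrow$ \ref{item:cenr}, \ref{item:ccpct}, \ref{item:be}, \ref{item:join}:} A torsion-free compact $p$-adic Lie group is metrizable and has finite cohomological dimension \cite{lazard,serrecd}. Apply Theorem \ref{th:enr}, Lemma \ref{le:contr}, Corollary \ref{cor:cpct} and Theorem \ref{th:bu} respectively.

  \medskip\noindent\textbf{\ref{item:cenr} $\Rightarrow$ \ref{item:tf}:} By Smith theory \cite[Chapter III]{bredon}, a group of prime order acting on a contractible ENR has a fixed point.

  \medskip\noindent\textbf{\ref{item:ccpct} $\Rightarrow$ \ref{item:be}:} As in the proof of Corollary \ref{cor:cpct}, $E\bH$ maps equivariantly to the given compact free space.

  \medskip\noindent\textbf{\ref{item:be} or \ref{item:join} $\Rightarrow$ \ref{item:tf}:} Either condition gives a compact Hausdorff free $\bH$-space $Z$ that receives equivariant maps from all the finite joins $\bH^{*k}$. We now argue as in \cite[Lemma 1.6]{ch}. If $\bK\le\bH$ had prime order, compactness would give a $\bK$-map $Z\to\bK^{*l}$ for some $l$. There would then be $\bK$-maps $\bK^{*k}\to\bK^{*l}$ with $k>l$, contrary to the Borsuk--Ulam theorem of \cite{doldbu}.
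\end{proof}

\begin{remarks}
  \begin{enumerate}[(1),wide]
  \item For infinite $\bG$ the map $X\to X/\bG$ is nowhere locally trivial, since $X$ is locally connected and $\bG$ is not. Corollary \ref{cor:cpct} thus extends a bundle across the compactification as a free action, and does not assert that the extension is locally trivial. For compact Lie groups the two notions coincide.

  \item The dimension bounds come from the range of Lemma \ref{le:pi}, and we do not claim that they are optimal. Nor do the results give an action on a finite-dimensional manifold. They show that compactness, finite dimension and local contractibility do not suffice to exclude a free $p$-adic action, even when the orbit space is assumed finite-dimensional.
  \end{enumerate}
\end{remarks}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{ageev} S.~M. Ageev. Classifying spaces for free actions, and the Hilbert--Smith conjecture. \emph{Russian Acad. Sci. Sb. Math.} 75 (1993), 137--144.

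\bibitem{bdh} P.~F. Baum, L.~D\k{a}browski and P.~M. Hajac. Noncommutative Borsuk--Ulam-type conjectures. \emph{Banach Center Publ.} 106 (2015), 9--18.

\bibitem{bk} A.~K. Bousfield and D.~M. Kan. \emph{Homotopy limits, completions and localizations}. Lecture Notes in Math. 304, Springer, 1972.

\bibitem{bredon} G.~E. Bredon. \emph{Introduction to compact transformation groups}. Academic Press, 1972.

\bibitem{chapman} T.~A. Chapman. \emph{Lectures on Hilbert cube manifolds}. CBMS Regional Conf. Ser. in Math. 28, Amer. Math. Soc., 1976.

\bibitem{ch} A.~Chirvasitu. Equivariant compactifications, trivial embeddability and finite type. arXiv:2606.07913, 2026.

\bibitem{cdt} A.~Chirvasitu, L.~D\k{a}browski and M.~Tobolski. The weak Hilbert--Smith conjecture from a Borsuk--Ulam-type conjecture. arXiv preprint, 2016.

\bibitem{cf} P.~E. Conner and E.~E. Floyd. On the construction of periodic maps without fixed points. \emph{Proc. Amer. Math. Soc.} 10 (1959), 354--360.

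\bibitem{doldpart} A.~Dold. Partitions of unity in the theory of fibrations. \emph{Ann. of Math.} 78 (1963), 223--255.

\bibitem{doldbook} A.~Dold. \emph{Lectures on algebraic topology}. Springer, 1972.

\bibitem{doldbu} A.~Dold. Simple proofs of some Borsuk--Ulam results. \emph{Contemp. Math.} 19 (1983), 65--69.

\bibitem{dran} A.~N. Dranishnikov. On free actions of zero-dimensional compact groups. \emph{Math. USSR-Izv.} 32 (1989), 217--232.

\bibitem{dw} A.~N. Dranishnikov and J.~E. West. Compact group actions that raise dimension to infinity. \emph{Topology Appl.} 80 (1997), 101--114.

\bibitem{edwards} R.~D. Edwards. Cantor groups, their classifying spaces, and their actions on ENR's. Lectures at the Workshop in Geometric Topology, 1999.

\bibitem{eng} R.~Engelking. \emph{Dimension theory}. North-Holland, 1978.

\bibitem{lazard} M.~Lazard. Groupes analytiques $p$-adiques. \emph{Publ. Math. IH\'ES} 26 (1965).

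\bibitem{levin} M.~Levin. Resolving compacta by a free $p$-adic action. arXiv preprint.

\bibitem{mather} M.~Mather. Counting homotopy types of manifolds. \emph{Topology} 4 (1965), 93--94.

\bibitem{pardon} J.~Pardon. The Hilbert--Smith conjecture for three-manifolds. \emph{J. Amer. Math. Soc.} 26 (2013), 879--899.

\bibitem{rw} F.~Raymond and R.~F. Williams. Examples of $p$-adic transformation groups. \emph{Ann. of Math.} 78 (1963), 92--106.

\bibitem{serrecd} J.-P. Serre. Sur la dimension cohomologique des groupes profinis. \emph{Topology} 3 (1965), 413--420.

\bibitem{serre} J.-P. Serre. \emph{Galois cohomology}. Springer, 1997.

\bibitem{walsh} J.~J. Walsh. Dimension, cohomological dimension, and cell-like mappings. In \emph{Shape theory and geometric topology}, Lecture Notes in Math. 870, Springer, 1981, 105--118.

\bibitem{wh} G.~W. Whitehead. \emph{Elements of homotopy theory}. Springer, 1978.

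\bibitem{zyang} Z.~Yang. A construction of classifying spaces for $p$-adic group actions. \emph{Topology Appl.} 153 (2005), 161--170.

\end{thebibliography}

\end{document}
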